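\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\bE{\mathbb{E}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\wh{\widehat}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Free Energy and First-Order Transition of the Coupled\\ Sachdev-Ye-Kitaev Model of Maldacena and Qi}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Maldacena and Qi predicted that two weakly coupled copies of the Sachdev-Ye-Kitaev (SYK) model undergo a first-order transition, which they interpreted as the passage from two black holes to a traversable wormhole. We prove a variational formula for the limiting free energy of this model, for every temperature, every coupling and every even interaction order $q\geq4$. We then show that the correlation between the copies jumps at a positive critical coupling. For $q\geq 6$ this holds at all sufficiently low temperatures, and for $q=4$ at all sufficiently low temperatures outside a set of logarithmic density zero. The formula is obtained by reducing the imaginary-time self-overlap to finitely many modes, with errors that are uniform in the number of fermions.
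\end{abstract}

\section{Introduction}

We study two copies, labelled $L$ and $R$, of a system of $N$ Majorana fermions with the same random $q$-body interaction, where $q\geq4$ is a fixed even integer. The fermions are self-adjoint operators $\gamma_j^a$ on $\mathbb{C}^{2^N}$, for $1\leq j\leq N$ and $a\in\{L,R\}$, with $\{\gamma_j^a,\gamma_k^b\}=2\delta_{jk}\delta_{ab}$. For $I=\{j_1<\dots<j_n\}$ we write $\gamma_I^a=\gamma_{j_1}^a\cdots\gamma_{j_n}^a$. The Hamiltonian is
\begin{equation}\label{eq:H}
H_N=H^L+H^R+i\mu\sum_{j=1}^N\gamma_j^L\gamma_j^R,\quad
H^L=i^{q/2}\sum_{|I|=q}J_I\gamma_I^L,\quad H^R=(-i)^{q/2}\sum_{|I|=q}J_I\gamma_I^R.
\end{equation}
Here $\mu\geq0$, and the $J_I$ are independent centered Gaussians of variance $v_N=(q-1)!/N^{q-1}$. At inverse temperature $\beta>0$, the partition function, the specific free energy and the correlation between the copies are
\[
Z_N=\tr e^{-\beta H_N},\qquad f_N=\frac1N\log Z_N,\qquad m_N=\frac1\beta\,\partial_\mu\bE f_N .
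\]
Thus $m_N$ is the averaged Gibbs expectation of $-i\gamma_1^L\gamma_1^R$.

For $\mu=0$ the copies decouple and each is an SYK model \cite{SY,Kit,MS}. Its free energy is self-averaging and asymptotically equal to the annealed one \cite{ACKK}. Gamarnik-Pernice-Schmidhuber-Zlokapa \cite{GPSZ} proved that the limit exists at high temperature. He \cite{He} then identified it at every temperature. He showed that the Schwinger-Dyson equation has a unique physical solution and integrated the energy along this solution.

For $\mu>0$, the model \eqref{eq:H} was introduced by Maldacena and Qi \cite{MQ} as a quantum description of an eternal traversable wormhole. They studied its saddle point equations in a low-energy approximation, at large $q$, and numerically for $q=4$; see also \cite{GNRV}. They found two competing solutions. In the first the copies are almost uncorrelated, and in the second they are strongly entangled. The two are predicted to exchange dominance in a first-order transition of Hawking-Page type, at a coupling of order $\beta^{-1+1/q}$. To our knowledge, neither the transition nor the existence of the limiting free energy at low temperature has been proved. The uniqueness on which \cite{He} relies is exactly what fails at the transition.

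The goal of this paper is to prove both statements. We follow the strategy that Adhikari and Brennecke \cite{AB} introduced for the quantum Sherrington-Kirkpatrick model, developed further in \cite{MW}. The imaginary-time self-overlap serves as the order parameter, it is cut down to finitely many modes with errors uniform in $N$, and the free energy becomes a supremum over its values. In \cite{AB} the reduced model is a classical vector spin glass. No classical model is available here, and we access the modes through auxiliary free fermions whose propagators span a dense set. This device is due to He \cite{He}. We combine it with concentration at maximizers of a penalized free energy, as in Mourrat \cite{Mou}, with an adaptive interpolation in the spirit of \cite{BM}, and with a Gronwall argument modelled on \cite{Tal}. The proof of the transition uses reflection positivity between the copies (compare \cite{JP}) and the thermofield double trial state proposed in \cite{MQ}. It does not assume the conformal low-temperature limit of the SYK model.

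\section{Imaginary-Time Formulation and Main Results}

For a Hamiltonian $H$, write $O(\tau)=e^{\tau H}Oe^{-\tau H}$. Expectations of products of such operators are always Gibbs expectations of time-ordered products, with the usual fermionic signs. Odd operators are extended antiperiodically from $[0,\beta)$ to $\bR$. H\"older's inequality for Schatten norms gives
\begin{equation}\label{eq:holder}
|\la O_1(\tau_1)\cdots O_k(\tau_k)\ra_H|\leq\|O_1\|\cdots\|O_k\|.
\end{equation}
Inside such expectations, the self-overlap is the $2\times2$ matrix with entries
\[
R^{ab}(\tau,\tau')=\frac1N\sum_{j=1}^NR_j^{ab}(\tau,\tau'),\qquad R_j^{ab}(\tau,\tau')=\gamma_j^a(\tau)\gamma_j^b(\tau').
\]
To leading order, the covariance of the interaction is a sum of $q$-th powers of these entries. We will see that the relevant values of $R$ are described by two real functions. The function $S(\tau-\tau')$ gives the diagonal entries, and $iA(\tau-\tau')$ gives the entry $R^{LR}$.

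Let $\cG$ be the set of pairs $G=(S,A)$ of functions on $(0,\beta)$ of the form
\begin{equation}\label{eq:lehmann}
S(\tau)=\int\frac{\cosh(E(\beta/2-\tau))}{\cosh(\beta E/2)}\,\nu(dE),\qquad
A(\tau)=\int\frac{\sinh(E(\beta/2-\tau))}{\cosh(\beta E/2)}\,\nu(dE),
\end{equation}
where $\nu$ is a positive measure on $\bR$ of mass at most one. In particular $|A|\leq S\leq1$. Let $\omega_n=(2n+1)\pi/\beta$ for $n\in\bZ$. We set $\wh\varphi_n=\int_0^\beta\sin(\omega_n\tau)\varphi(\tau)d\tau$ if $\varphi$ is symmetric about $\beta/2$, and $\wh\varphi_n=\int_0^\beta\cos(\omega_n\tau)\varphi(\tau)d\tau$ if it is antisymmetric. For $G\in\cG$ this gives
\begin{equation}\label{eq:stieltjes}
\wh A_n+i\wh S_n=\int\frac{2\,\nu(dE)}{E-i\omega_n}.
\end{equation}
Define
\[
u_n=\frac{\omega_n}2+\big(\wh{S^{q-1}}\big)_n,\qquad y_n=\mu+\big(\wh{A^{q-1}}\big)_n,
\]
and the functional
\[
\cF(G)=\log2+\sum_{n\geq0}\log\frac{u_n^2+y_n^2}{(\omega_n/2)^2}-\frac{q-1}q\,\beta\int_0^\beta\big(S^q+A^q\big)\,d\tau .
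\]
In our normalization, the Schwinger-Dyson equations of \cite{MQ} are
\begin{equation}\label{eq:SD}
\wh S_n=\frac{u_n}{u_n^2+y_n^2},\qquad \wh A_n=\frac{y_n}{u_n^2+y_n^2}\qquad(n\in\bZ).
\end{equation}

\begin{theorem}\label{thm:formula}
For all $\beta>0$ and $\mu\geq0$, $f_N$ converges almost surely and in expectation to
\[
f(\beta,\mu)=\max_{G\in\cG}\cF(G).
\]
Every maximizer solves \eqref{eq:SD}.
\end{theorem}

The function $f(\beta,\cdot)$ is convex. Let $m_\pm(\beta,\mu)$ be its right and left derivatives, divided by $\beta$. Wherever they agree, they equal $\lim_Nm_N$. Set $\ell(\beta)=\log\beta$ if $q=4$, and $\ell(\beta)=1$ if $q\geq6$.

\begin{theorem}\label{thm:transition}
There are constants $c,C,\beta_0>0$ and a set $\cE\subset[\beta_0,\infty)$, all depending only on $q$, with
\[
\cE=\emptyset\quad\text{if }q\geq6,\qquad\qquad\int_\cE\frac{d\beta}{\beta\log\beta}<\infty\quad\text{if }q=4,
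\]
such that the following holds. For every $\beta\in[\beta_0,\infty)\setminus\cE$ there is $\mu_c\in[c\beta^{-1-2/q},\beta^{-1+2/q}]$ with
\[
m_+(\beta,\mu_c)-m_-(\beta,\mu_c)\geq c\beta^{-2/q}.
\]
For $0<\mu<\mu_c$ one has the linear response bound $m_+(\beta,\mu)\leq C\mu\beta^{1-4/q}\ell(\beta)$.
\end{theorem}

The integral of $1/(\beta\log\beta)$ over $[\beta_0,\infty)$ diverges, so a first-order transition occurs at arbitrarily low temperatures for every $q$. The bound on the jump has the same order as the correlation inside a single SYK model at time separation $\beta/2$; see Lemma \ref{lm:power}.

Two points remain open. The predicted order $\beta^{-1+1/q}$ of $\mu_c$ lies in our interval, but we do not prove it. We also do not show that $\cE$ is empty for $q=4$. This would follow from the bound $\sigma(\theta)=o(1/\log\theta)$ for the quantity in \eqref{eq:sigma}, which is expected to be of order $1/\theta$.

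\section{Finite Dimensional Reduction and Proof of Theorem \ref{thm:formula}}

In this section $\beta$ and $\mu$ are fixed, and constants may depend on them. We cannot assume that $R$ respects the symmetry between the copies, so we first work with general matrix kernels.

Let $\cH$ be the real Hilbert space of square integrable functions $Q$ from $(0,\beta)$ to the Hermitian $2\times2$ matrices with $Q(\beta-\tau)=Q(\tau)^T$. We extend them antiperiodically. The inner product is $(Q,Q')=\frac\beta2\int_0^\beta\tr QQ'\,d\tau$, and the norm is $|Q|$. We introduce four real components by
\[
Q_{LL}=Q_S+Q_D,\qquad Q_{RR}=Q_S-Q_D,\qquad Q_{LR}=Q_X+iQ_A.
\]
A kernel is \emph{causal} if
\[
Q(\tau)=\int k_E(\tau)\,\rho(dE),\qquad k_E(\tau)=\frac{e^{E(\beta/2-\tau)}}{\cosh(\beta E/2)},
\]
for a finite measure $\rho$ with positive semi-definite values and $\rho(-dE)=\rho(dE)^T$. Let $\cC_M$ be the set of causal kernels with $Q_{aa}(0+)=\rho_{aa}(\bR)\leq M$ for $a=L,R$. It is convex and compact (Lemma \ref{lm:bath}). With the Pauli matrix $\sigma^y$, the projection $\Pi Q=(Q+\sigma^yQ\sigma^y)/2$ deletes $Q_D$ and $Q_X$ and preserves $\cC_M$. We call $Q$ \emph{symmetric} if $\Pi Q=Q$. The map $Q\mapsto(Q_S,Q_A)$ identifies the symmetric kernels in $\cC_1$ with $\cG$.

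Let $q'=q/(q-1)$. Put $s_{ab}=1$ for $a=b$ and $s_{ab}=(-1)^{q/2}$ otherwise, and define
\[
\Phi(Q)=\frac\beta{2q}\int\sum_{a,b}s_{ab}Q_{ab}^q,\qquad
\Phi_+(Q)=\frac\beta{2q}\int\sum_{a,b}|Q_{ab}|^q,\qquad
\Psi(Q)=\frac\beta{2q'}\int\sum_{a,b}|Q_{ab}|^{q'}.
\]
The interaction produces the non-convex functional $\Phi$, and $\Phi_+\geq\Phi$ is a convex majorant. The gradient of $\Phi_+$ is $\Gamma(Q)_{ab}=|Q_{ab}|^{q-2}Q_{ab}$, and that of $\Psi$ is $\Gamma^{-1}$. By Young's inequality,
\begin{equation}\label{eq:young}
(\Sigma,G)\leq\Phi_+(G)+\Psi(\Sigma),\quad\text{with equality if }\Sigma=\Gamma(G).
\end{equation}
The kernel $\Gamma(Q)$ is the entrywise product of $q/2$ copies of $Q$ and $q/2-1$ copies of $Q^T$. A product of functions $k_E$ is a positive multiple of another such function. The Schur product theorem therefore gives $\Gamma(\cC_1)\subset\cC_1$. We will repeatedly use the following consequence.
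\begin{quote}
$(\ast)$ Suppose that $\Sigma$ maximizes $\Lambda-\Psi$ over $\cC_1$, and that $\Lambda$ has gradient $G\in\cC_1$ at $\Sigma$. Then $\Sigma=\Gamma(G)$.
\end{quote}
Indeed, $\Gamma(G)$ is a competitor, so $(G-\Gamma^{-1}(\Sigma),\Gamma(G)-\Sigma)\leq0$, and $\Gamma$ is strictly monotone.

We now enrich the model. For $s\in[0,1]$, let $H_{N,s}$ be \eqref{eq:H} with $J_I$ replaced by $\sqrt sJ_I$. For causal $\Delta$, set $(\Delta,R)=\frac12\iint\tr\Delta(\tau-\tau')R(\tau,\tau')\,d\tau d\tau'$ and
\[
Z(s,\Delta)=\tr e^{-\beta H_{N,s}}\,\big\la e^{N(\Delta,R)}\big\ra_{H_{N,s}},\qquad F_N(s,\Delta)=\frac1N\log\bE Z(s,\Delta).
\]
The exponential is defined by its time-ordered series. By Lemma \ref{lm:bath}, it describes a bath of free fermions attached to each site. From now on, $\la\cdot\ra$ denotes the expectation in the system with bath, averaged over $J$ with the weight $Z(s,\Delta)/\bE Z(s,\Delta)$. It is invariant under permutations of the sites and obeys \eqref{eq:holder}. The gradient of $F_N$ in $\Delta$ is the Green's function $G=\la R\ra\in\cC_1$. We write $\psi(\Delta)=F_N(0,\Delta)$, which is the free energy of one site. It is computed in Lemma \ref{lm:site}.

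Let $V_I=i^{q/2}\gamma_I^L+(-i)^{q/2}\gamma_I^R$. Gaussian integration by parts and \eqref{eq:holder} give, for any operator $O$ and any product $Y$ of Majorana fields,
\begin{equation}\label{eq:ibp}
|\la J_I\,O(\tau)Y\ra|\leq2\beta v_N\|O\|.
\end{equation}
Reordering the fields in $V_I(\tau)V_I(\tau')$, we obtain in the same way
\begin{equation}\label{eq:ds}
\partial_sF_N=\frac{v_N}{2N}\binom Nq\sum_{a,b}s_{ab}\iint\Big\la\prod_{j=1}^qR_j^{ab}(\tau,\tau')\Big\ra\,d\tau d\tau'.
\end{equation}
The prefactor tends to $1/(2q)$. To factorize the right side we add a small, optimally chosen bath. Let
\[
\Delta_0=\sum_{l\geq1}2^{-l-1}(k_{1/l}+k_{-1/l})\,\mathrm{Id}\in\cC_1
\]
and, for $\delta\in(0,1]$,
\begin{equation}\label{eq:reg}
F_N^\delta(s,\Delta)=\max_{B\in\cC_3}\Big[F_N(s,\Delta+\delta B)-\frac\delta2|B-\Delta_0|^2\Big].
\end{equation}
Since $F_N$ is Lipschitz in $\Delta$ uniformly in $N$, we have $|F_N^\delta-F_N|\leq C\delta$.

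\begin{lemma}\label{lm:red}
Fix $\delta$ and $M$. Let $B$ be a maximizer in \eqref{eq:reg}, and let $G$ be the Green's function at $(s,\Delta+\delta B)$. Then, as $N\to\infty$,
\[
(\partial_sF_N)(s,\Delta+\delta B)=\Phi(G)+o(1),
\]
uniformly in $s\in[0,1]$, $\Delta\in\cC_M$ and the choice of $B$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $\delta$ and $M$.

\emph{Step 1: a single mode concentrates.} The function maximized in \eqref{eq:reg} has gradient $\delta(G+\Delta_0-B)$. Testing against the competitor $G+\Delta_0\in\cC_2$ shows that $B=G+\Delta_0$. Fix $l$ and put $E=1/l$. If $Q=Pk_E+P^Tk_{-E}$ with $P$ Hermitian, then $B+xQ\in\cC_3$ for all small real $x$. Hence
\begin{equation}\label{eq:hess}
D^2F_N[Q,Q]\leq|Q|^2/\delta .
\end{equation}
The kernel $\Delta+\delta B$ is the sum of a causal kernel and $\frac12\lambda^2(k_E+k_{-E})\mathrm{Id}$, where $\lambda^2=\delta2^{-l}$. In the notation of Lemma \ref{lm:bath}, the second part is produced by two fermions $d_j^L,d_j^R$ per site, where $d_j^b$ has energy $E$ and coupling vector $\lambda e_b$. We approximate the first part by finite baths. At fixed $N$ this costs at most a factor $2$ in \eqref{eq:hess}, and the bounds \eqref{eq:mode} and \eqref{eq:lip} below pass to the limit. So we may work with a finite-dimensional Hamiltonian $H$.

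For $a,b\in\{L,R\}$ and $\zeta\in\{1,i\}$, consider the self-adjoint operator
\[
W=\sum_{j=1}^Ni\gamma_j^a\big(\zeta d_j^b+\bar\zeta d_j^{b*}\big).
\]
Adding $xW$ to $H$ turns $\lambda e_b$ into $\lambda e_b+x\zeta e_a$. This changes the bath by $xQ_1+x^2Q_2$, where $Q_1,Q_2$ are bounded and of the form used in \eqref{eq:hess}. Differentiating $NF_N$ twice in $x$ gives
\[
\beta\int_0^\beta\la W(\tau)W\ra\,d\tau-\beta^2\la W\ra^2=ND^2F_N[Q_1,Q_1]+2N(G,Q_2)\leq C_lN.
\]
Harris' inequality \cite{Har} states that
\[
\la W^2\ra_H\leq\frac1\beta\int_0^\beta\la W(\tau)W\ra_H\,d\tau+\frac\beta{12}\la[W,[H,W]]\ra_H,
\]
and we average it over $J$. The double commutator consists of $N$ bounded on-site terms and of the terms $\sqrt sJ_I[W,[V_I,W]]$. Since $\|[W,[V_I,W]]\|\leq C$, its expectation is $O(N)$ by \eqref{eq:ibp}. Thus $\widetilde W=(W-\la W\ra)/N$ satisfies $\|\widetilde W\|\leq2$ and $\la\widetilde W^2\ra\leq C_l/N$.

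\emph{Step 2: a single mode factorizes.} Fix $k\leq q$. Let $Y$ be a product of at most $2q$ Majorana fields of the sites $1,\dots,k-1$, at arbitrary times, and set
\[
\varphi(\tau,t)=\la R_k^{ab}(\tau,\tau-t)Y\ra-G_{ab}(t)\la Y\ra,\qquad0<t<\beta.
\]
Let $0<\alpha\leq1/2$, and suppose that $\tau$ has cyclic distance at least $\alpha\beta$ from all times in $Y$. For fixed $J$, with Gibbs density matrix $\varrho$, H\"older's inequality and complex interpolation of Schatten norms give
\[
|\la\widetilde W(\tau)Y\ra_H|\leq\|\widetilde W\varrho^\alpha\|_{1/\alpha}\leq\|\widetilde W\|^{1-2\alpha}\|\widetilde W\varrho^{1/2}\|_2^{2\alpha}\leq2\la\widetilde W^2\ra_H^\alpha .
\]
By Jensen's inequality, $|\la\widetilde W(\tau)Y\ra|\leq C_lN^{-\alpha}$. The operator $\sum_j\gamma_j^ad_j^b$ is a linear combination of the two operators $W$. Using the symmetry among the sites $j\geq k$, we obtain
\[
\big|\la(\gamma_k^ad_k^b)(\tau)Y\ra-\la\gamma_k^ad_k^b\ra\la Y\ra\big|\leq C_lN^{-\alpha}.
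\]
Next, $[H,d_k^b]=-Ed_k^b+i\lambda\gamma_k^b$, and $d_k^b$ anticommutes with all $\gamma$'s. Solving this equation of motion with antiperiodic boundary conditions gives
\[
\la(\gamma_k^ad_k^b)(\tau)Y\ra=\frac{i\lambda}2\int_0^\beta k_E(t)\la R_k^{ab}(\tau,\tau-t)Y\ra\,dt,
\]
and the same identity holds for $Y=1$. Consequently,
\begin{equation}\label{eq:mode}
\Big|\int_0^\beta k_{1/l}(t)\varphi(\tau,t)\,dt\Big|\leq C_lN^{-\alpha}.
\end{equation}

\emph{Step 3: finitely many modes suffice.} The on-site part of $[H,\gamma_k^a]$ is bounded. The remaining part is $\sqrt s\sum_{I\ni k}J_I[V_I,\gamma_k^a]$, and its expectations are bounded by \eqref{eq:ibp}, because $v_N\binom{N-1}{q-1}\leq1$. Moreover, $\varphi$ is continuous when $\tau$ or $\tau-t$ crosses a time in $Y$, since $Y$ does not involve the site $k$. Therefore
\begin{equation}\label{eq:lip}
|\varphi|\leq2,\qquad|\varphi(\tau,t)-\varphi(\tau',t')|\leq C\big(|\tau-\tau'|+|t-t'|\big),
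\end{equation}
with $C$ independent of $N$. Letting $N\to\infty$ and then $\alpha\to0$, we see that for each $l$ the left side of \eqref{eq:mode} tends to zero uniformly in all $\tau$.

A Laplace transform that vanishes at all points $1/l$ vanishes identically. By the Arzel\`a-Ascoli theorem, for each $\eps>0$ there are therefore $l_\eps$ and $\eps'>0$ with the following property. Any function of $t$ that obeys \eqref{eq:lip}, and whose integrals against $k_{1/l}$ are at most $\eps'$ in modulus for $l\leq l_\eps$, is bounded by $\eps$. The number $l_\eps$ does not depend on $N$. It follows that $\sup|\varphi|\to0$, uniformly in $Y$.

We apply this with $Y=\prod_{j<k}R_j^{ab}(\tau,\tau')$ for $k=2,\dots,q$. It shows that the expectation in \eqref{eq:ds} is $G_{ab}(\tau-\tau')^q+o(1)$, which proves the lemma.
\end{proof}

Below we use the following form of the envelope theorem. Let $w(s)$ be the maximum, over a compact set, of a family of differentiable functions of $s$ with uniformly bounded derivatives. Then $w$ is Lipschitz, and for almost every $s$ its derivative equals the partial derivative at any maximizer. We first bound $F_N$ from above.

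\begin{lemma}\label{lm:upper}
Uniformly in $s\in[0,1]$ and $\Delta\in\cC_M$,
\[
F_N(s,\Delta)\leq\max_{\Sigma\in\cC_1}\big[\psi(\Delta+s\Sigma)-s\Psi(\Sigma)\big]+o(1).
\]
\end{lemma}
\begin{proof}
For $0\leq r\leq s$, let
\[
w(r)=\max_{\Sigma\in\cC_1}\big[F_N^\delta(r,\Delta+(s-r)\Sigma)-(s-r)\Psi(\Sigma)\big].
\]
Let $r<s$, take a joint maximizer $(\Sigma,B)$, and let $G$ be its Green's function. Then $\Sigma=\Gamma(G)$ by $(\ast)$. Lemma \ref{lm:red} and \eqref{eq:young} give, for almost every $r$,
\[
w'(r)=\Phi(G)-(\Sigma,G)+\Psi(\Sigma)+o(1)=\Phi(G)-\Phi_+(G)+o(1)\leq o(1).
\]
Hence $w(s)\leq w(0)+o(1)$. This is the claim up to an error $C\delta$, and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
We prove that, for every symmetric $\Delta\in\cC_1$,
\begin{equation}\label{eq:P}
\lim_{N\to\infty}F_N(1,\Delta)=P(\Delta):=\max_{\Sigma\in\cC_1}\big[\psi(\Delta+\Sigma)-\Psi(\Sigma)\big].
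\end{equation}
The upper bound is Lemma \ref{lm:upper}. By Lemma \ref{lm:site}, $\psi(\Delta+\Sigma)\leq\psi(\Delta+\Pi\Sigma)$, and by convexity $\Psi(\Pi\Sigma)\leq\Psi(\Sigma)$. So the maximum is attained at a symmetric $\Sigma_*$. Fix $\eta\in(0,1)$. For $0\leq s\leq1-\eta$, put $\bar s=1-s-\eta$ and
\[
w(s)=\max_{\Sigma\in\cC_1}\big[F_N^\delta(s,\Delta+\bar s\Sigma_*+\eta\Sigma)-\eta\Psi(\Sigma)\big]-\bar s\Psi(\Sigma_*).
\]
Choosing $\Sigma=\Sigma_*$ gives $w(0)\geq P(\Delta)-C\delta$. At a maximizer we again have $\Sigma=\Gamma(G)$. Lemma \ref{lm:red} and \eqref{eq:young} yield
\begin{equation}\label{eq:wprime}
w'(s)=\Phi(G)-(\Sigma_*,G)+\Psi(\Sigma_*)+o(1)\geq-\big[\Phi_+(G)-\Phi(G)\big]+o(1).
\end{equation}

To control the bracket, write $G_A+iG_X=re^{i\phi}$ pointwise in $\tau$. Since $q$ is even, $1-\cos q\phi\leq\frac{q^2}2\sin^2\phi$, so that
\[
\Phi_+(G)-\Phi(G)=\frac\beta q\int r^q(1-\cos q\phi)\leq\frac{\beta q}2\int r^q\sin^2\phi.
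\]
On the other hand, $|\Sigma_{LR}|^{q'}=r^q$ and $|\Sigma_A|=|\Sigma_{LR}||\cos\phi|$. The diagonal entries contribute non-negatively to $\Psi(\Sigma)-\Psi(\Pi\Sigma)$, so
\[
\Psi(\Sigma)-\Psi(\Pi\Sigma)\geq\frac\beta{q'}\int r^q\big(1-|\cos\phi|^{q'}\big)\geq\frac\beta{2q'}\int r^q\sin^2\phi.
\]
Hence
\begin{equation}\label{eq:defect}
\Phi_+(G)-\Phi(G)\leq qq'\big[\Psi(\Sigma)-\Psi(\Pi\Sigma)\big].
\end{equation}

Now let $\Sigma'\in\cC_1$ and $\bar\Sigma=\bar s\Sigma_*+\eta\Sigma+s\Sigma'\in\cC_1$. By the definition of $P$ and the convexity of $\Psi$,
\[
\psi(\Delta+\bar\Sigma)\leq\psi(\Delta+\Pi\bar\Sigma)\leq P(\Delta)+\bar s\Psi(\Sigma_*)+\eta\Psi(\Pi\Sigma)+s\Psi(\Sigma').
\]
Inserting this into Lemma \ref{lm:upper}, we find
\begin{equation}\label{eq:gap}
w(s)\leq P(\Delta)-\eta\big[\Psi(\Sigma)-\Psi(\Pi\Sigma)\big]+C\delta+o(1).
\end{equation}
By \eqref{eq:wprime}--\eqref{eq:gap}, the deficit $D=P(\Delta)-w$ satisfies $D(0)\leq C\delta$ and
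\[
D'\leq\frac{qq'}\eta\big(D+C\delta\big)+o(1).
\]
Gronwall's lemma gives $D(1-\eta)\leq Ce^{qq'/\eta}\delta+o(1)$. Also $w(1-\eta)\leq F_N(1,\Delta)+C\eta+C\delta$. Letting $N\to\infty$, then $\delta\to0$, then $\eta\to0$ proves \eqref{eq:P}.

Finally, take $\Delta=0$. By Lemma \ref{lm:site}, $\cF(G)=\psi(\Gamma(G))-\Psi(\Gamma(G))\leq P(0)$ for $G\in\cG$. By $(\ast)$, $\Sigma_*=\Gamma(G_*)$ with $G_*=\nabla\psi(\Sigma_*)\in\cG$, so $\max\cF=P(0)$. If $G$ maximizes $\cF$, then $(\ast)$ applied to $\Gamma(G)$ gives $G=\nabla\psi(\Gamma(G))$, which is \eqref{eq:SD}. Lemma \ref{lm:conc} transfers the convergence from $F_N(1,0)$ to $f_N$.
\end{proof}

\section{Low Temperature Bounds and Proof of Theorem \ref{thm:transition}}

In this section the constants $c,C,C_0,C_1,\dots$ depend only on $q$. We call a maximizer of $\cF$ \emph{positive} if $\wh A_n\geq0$ for all $n$.

\begin{lemma}\label{lm:pos}
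For all $\beta,\mu>0$ there is a positive maximizer. It can be chosen as the limit, along a sequence $N\to\infty$, of Green's functions of the enriched model with $s=1$ and symmetric baths that tend to zero.
\end{lemma}
\begin{proof}
Let $B\in\cC_1$ be symmetric and $0<\delta\leq\mu/\beta$. The substitution $\gamma^L\mapsto\gamma^R$, $\gamma^R\mapsto-\gamma^L$, $J\mapsto(-1)^{q/2}J$ leaves the model with bath $\delta B$ invariant and exchanges $H^L$ and $H^R$. Its Green's function is therefore symmetric.

We claim that it also satisfies $\wh A_n\geq0$. The part of the exponent that couples the two copies is
\[
-i\sum_j\iint y(\tau-\tau')\gamma_j^L(\tau)\gamma_j^R(\tau')\,d\tau d\tau',
\]
where $y$ has Fourier coefficients $\mu+\delta(\wh{B_A})_n\geq0$. For fixed $J$, insert $-i\iint e^{i\omega_n(\tau-\tau')}\gamma_1^L(\tau)\gamma_1^R(\tau')$ into the partition function and expand in $y$. Consider a term with $k$ pairs of fields. The normalized trace factorizes into an $L$-part and an $R$-part, and both vanish for odd $k$. For even $k$, the sign that arises from separating the two kinds of fields cancels $(-i)^k$. The antilinear isomorphism $\gamma^L\mapsto\gamma^R$ sends $H^L$ to $H^R$ and preserves the real kernel $B_S$. Hence the $R$-part is the complex conjugate of the $L$-part, as a function of the times. The term is thus a tensor product of positive semi-definite kernels, evaluated on the $L$-part and its conjugate. It is non-negative, which proves the claim.

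Let $B_N$ maximize $F_N(1,\delta B)-\frac\delta2|B|^2$ over symmetric $B\in\cC_1$. As in Step 1 above, $B_N$ equals the Green's function at $(1,\delta B_N)$. The convergence \eqref{eq:P} is uniform, by equicontinuity. So a subsequence of $B_N$ converges to a maximizer $B_\delta$ of $P(\delta B)-\frac\delta2|B|^2$. Let $\Sigma_\delta$ be a symmetric maximizer in $P(\delta B_\delta)$. Optimality in $B$ gives $B_\delta=\nabla\psi(\delta B_\delta+\Sigma_\delta)$, and then $(\ast)$ gives $\Sigma_\delta=\Gamma(B_\delta)$. Any limit point of $B_\delta$ as $\delta\to0$ therefore maximizes $\cF$, and it is positive. A diagonal argument completes the proof.
\end{proof}

For a positive maximizer, set $m=A(0)=\sup|A|$. The function $\mu\mapsto\cF(G)$ lies below $f(\beta,\cdot)$, touches it at the given $\mu$, and has derivative $\sum_{n\in\bZ}\wh A_n=\beta m$ there. Hence $m_-\leq m\leq m_+$. By Lemma \ref{lm:quad} and convexity,
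\begin{equation}\label{eq:mlin}
m_+(\beta,\mu)\leq4\beta\mu\qquad(\mu\geq0).
\end{equation}
In particular, every limit point of positive maximizers as $\mu\downarrow0$ solves \eqref{eq:SD} with $\mu=0$ and $A=0$. We call such a solution \emph{decoupled}.

The next lemma gives power laws for all solutions. Write $K_n=(u_n^2+y_n^2)^{-1}$.

\begin{lemma}\label{lm:power}
Let $G\in\cG$ solve \eqref{eq:SD}. For $0<\tau\leq\beta/2$ and $n\geq0$,
\[
S(\tau)\leq C\tau^{-2/q},\qquad\frac{\omega_n}2\leq u_n\leq\frac{\omega_n}2+C\omega_n^{1-2/q},\qquad K_n\leq C\omega_n^{-2+4/q}.
\]
If $G$ is decoupled, then also $S(\tau)\geq c\tau^{-2/q}$ for $1\leq\tau\leq\beta/2$.
\end{lemma}
\begin{proof}
For $\tau\leq\beta/2$, the integrand defining $S$ in \eqref{eq:lehmann} lies between $e^{-|E|\tau}$ and $2e^{-|E|\tau}$. Choose $n\geq0$ with $\omega_n\tau\in[\pi/6,\pi/2]$. Then $e^{-|E|\tau}\leq C\omega_n^2/(E^2+\omega_n^2)$, and \eqref{eq:stieltjes} gives $S(\tau)\leq C\wh S_n/\tau$. The function $S^{q-1}$ has a representation of the same form. So its transform is non-negative for $n\geq0$, and $S(\tau)^{q-1}\leq Cu_n/\tau$. Since $\wh S_nu_n\leq1$ by \eqref{eq:SD}, we get $S(\tau)^q\leq C\tau^{-2}$.

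The upper bound on $u_n$ follows from $|\sin\omega_n\tau|\leq\min(\omega_n\tau,1)$. Furthermore,
\begin{equation}\label{eq:nu}
\nu([-x,x])\leq eS(1/x)\leq Cx^{2/q}\qquad(x\geq2/\beta).
\end{equation}
A dyadic decomposition in \eqref{eq:stieltjes} now gives $K_n^{1/2}=|\wh A_n+i\wh S_n|\leq C\omega_n^{-1+2/q}$.

Let $G$ be decoupled and $\tau\geq1$, and choose $n$ as above. Then $\wh S_n=1/u_n\geq c\omega_n^{-1+2/q}$. By \eqref{eq:nu}, the region $|E|>\kappa\omega_n$ contributes at most $C\kappa^{-2+2/q}\omega_n^{-1+2/q}$ to $\wh S_n$, for $\kappa\geq1$. For a large constant $\kappa$ we conclude that $\nu([-\kappa\omega_n,\kappa\omega_n])\geq c\omega_n^{2/q}$. This implies the lower bound on $S(\tau)$.
\end{proof}

We now show that positive maximizers fall into two separated classes. For $q=4$, the linear response of $m$ is logarithmically large and has to be subtracted first. In that case we fix a decoupled solution $G^0$ at inverse temperature $\beta$, mark the associated quantities with a superscript $0$, and set $\chi_0=\beta^{-1}\sum_{n\in\bZ}K_n^0$. For $q\geq6$ we set $\chi_0=0$. By Lemma \ref{lm:power}, $0\leq\chi_0\leq C\ell(\beta)$ for $\beta\geq e$.

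\begin{lemma}\label{lm:dich}
There are $\eps\in(0,1]$ and $z_*>0$, depending only on $q$, with the following property. Let $\beta\geq e$ and $0<\tilde\mu:=\mu\beta^{1-2/q}\leq\eps$. For every positive maximizer, the number $\widetilde m=\beta^{2/q}(m-\mu\chi_0)$ satisfies
\[
\text{either}\quad|\widetilde m|\leq C\tilde\mu\leq z_*/4\qquad\text{or}\qquad\widetilde m\geq z_*/2.
\]
\end{lemma}
\begin{proof}
Let $K(\tau)=\beta^{-1}\sum_{n\in\bZ}K_ne^{-i\omega_n\tau}$, and let $\|\cdot\|_p$ be the norm of $L^p(0,\beta)$. Since $(2-4/q)q'>1$, the Hausdorff-Young inequality and Lemma \ref{lm:power} give $\|K\|_q\leq C\beta^{1-3/q}$. The second equation in \eqref{eq:SD} reads
\[
A=\mu K+A_1,\qquad A_1=K*A^{q-1}.
\]
The Fourier coefficients of $A^{q-1}$ are convolutions of non-negative sequences. Hence $A_1$ has non-negative Fourier coefficients, and $m_1:=A_1(0)=\sup|A_1|$. Put $z=\beta^{2/q}m_1$. Then $\beta^{1/q}\|A\|_q\leq C\tilde\mu+z$. Together with $m_1\leq\|K\|_q\|A\|_q^{q-1}$, this gives
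\[
z\leq C(\tilde\mu+z)^{q-1}.
\]
Therefore either $z<\tilde\mu$, or $z\geq z_*$ for a constant $z_*>0$. Since $m=\mu K(0)+m_1$, the lemma follows, for small $\eps$, once we show that
\begin{equation}\label{eq:chi}
|K(0)-\chi_0|\leq C\beta^{1-4/q}(1+z).
\end{equation}
Indeed, \eqref{eq:chi} gives $|\widetilde m-z|\leq C\tilde\mu(1+z)$. For $q\geq6$, \eqref{eq:chi} is immediate from Lemma \ref{lm:power}.

Let $q=4$. We have $|A|\leq\mu|K|+\min(S,m_1)$, and $\int\min(S,m_1)^3\leq Cm_1$ by Lemma \ref{lm:power}. Also $\mu^3\|K\|_3^3\leq C\mu^3\beta\leq C\mu$. Therefore
\[
|y_n|\leq\mu+\|A\|_3^3\leq C(1+z)\beta^{-1/2}.
\]
For $n\geq0$, set $r_n=u_n/u_n^0$ and $x_n=y_n/u_n^0$. By Lemma \ref{lm:power}, $u_n^0=(K_n^0)^{-1/2}$ is comparable to $\omega_n+\omega_n^{1/2}$, and
\[
0<r_n\leq C,\qquad r_n^2+x_n^2=K_n^0/K_n\geq c_0,\qquad|x_n|\leq C(1+z)(2n+1)^{-1/2}
\]
for a constant $c_0>0$. In particular, $\sum_{n\geq0}\min(x_n^4,1)\leq C(1+z)^2$. By Parseval's identity and \eqref{eq:SD},
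\[
0\leq\frac\beta2\int_0^\beta(S-S^0)\big(S^3-(S^0)^3\big)=\sum_{n\geq0}(r_n-1)\Big(\frac{r_n}{r_n^2+x_n^2}-1\Big).
\]
Each summand is at most $-c(r_n-1)^2+C\min(x_n^4,1)$. For $x_n^2>c_0/2$ this holds because all terms are bounded. Otherwise $r_n^2\geq c_0/2$, and the summand equals $-(r_n-1)^2/r_n+O(x_n^2|r_n-1|)$. It follows that $\sum_{n\geq0}(r_n-1)^2\leq C(1+z)^2$. Finally,
\[
|K_n-K_n^0|\leq CK_n^0\big(|r_n-1|+\min(x_n^2,1)\big),\qquad\sum_{n\geq0}(K_n^0)^2\leq C\beta^2,
\]
and the Cauchy-Schwarz inequality gives \eqref{eq:chi}.
\end{proof}

It remains to show that the second alternative occurs. Let $e_N$ be the expected ground state energy of $H^L+H^R$, multiplied by $-1/N$. At $\mu=0$ we have $0\leq\bE f_N-\beta e_N\leq\log2$. Since $\bE f_N$ converges for every $\beta$, $e_N$ converges to a number $e_\infty$. The function $g(\theta)=f(\theta,0)-\theta e_\infty$ is convex with values in $[0,\log2]$, so it is non-increasing. Thus
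\begin{equation}\label{eq:sigma}
\sigma(\theta):=g(\theta/2)-g(\theta)\geq0,\qquad\lim_{\theta\to\infty}\sigma(\theta)=0,\qquad\int_0^\infty\sigma(\theta)\frac{d\theta}\theta\leq(\log2)^2.
\end{equation}

\begin{lemma}\label{lm:tfd}
For all $\beta,\mu>0$ and $\theta\geq2$,
\[
f(\beta,\mu)-f(\beta,0)\geq c\beta\mu\,\theta^{-2/q}-2\frac\beta\theta\,\sigma(\theta)-\log2.
\]
\end{lemma}
\begin{proof}
Fix $J$. Let $\varrho$ be the Gibbs state of the enriched model with $s=1$, inverse temperature $\theta$, coupling $\mu'>0$ and a finite bath $\Delta$. Let $\mathfrak A$ be the Clifford algebra generated by all its fermions, with the Hilbert-Schmidt inner product and the parity automorphism $X\mapsto X^\natural$. The maps $X\mapsto\gamma_j^LX$ and $X\mapsto iX^\natural\gamma_j^L$ are self-adjoint and satisfy the relations of $\gamma_j^L$ and $\gamma_j^R$. In this representation, which is a multiple of the original one, $H_N$ acts by
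\[
X\mapsto H^LX+XH^L-\mu\sum_j\gamma_j^LX^\natural\gamma_j^L.
\]
The even unit vector $X=\varrho^{1/2}$ is the thermofield double of $\varrho$. Using it as a trial state gives
\[
\log Z_N(\beta,\mu)\geq-2\beta\tr(\varrho H^L)+\beta\mu\sum_j\tr\big(\varrho^{1/2}\gamma_j^L\varrho^{1/2}\gamma_j^L\big).
\]
We average this over $J$ with the weight $Z(1,\Delta)/\bE Z(1,\Delta)$ of the enriched model. By Lemma \ref{lm:conc}, the weight has bounded second moment and $\log Z_N$ has bounded variance. So the left side becomes $N\bE f_N+O(1)$, uniformly in the bath. The resulting inequality extends to all causal $\Delta$ by continuity. For symmetric $\Delta$ we have $\la H^L\ra=\la H^R\ra$, and hence
\[
\bE f_N(\beta,\mu)\geq-\frac\beta N\la H^L+H^R\ra+\beta\mu\,G_{LL}(\theta/2)-O(1/N).
\]

The function $x\mapsto F_N(x^2,\Delta)$ of the enriched model is convex, with derivative $-\theta\la H^L+H^R\ra/N$ at $x=1$. This derivative is therefore at least $2[F_N(1,\Delta)-F_N(1/4,\Delta)]$. We now pass to the limit along the sequence of Lemma \ref{lm:pos}, and then let $\mu'\downarrow0$ along a subsequence. The last expression tends to
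\[
2\big[f(\theta,0)-f(\theta/2,0)\big]=\theta e_\infty-2\sigma(\theta).
\]
Kernels in $\cC_1$ are equicontinuous inside $(0,\theta)$, so $G_{LL}(\theta/2)$ tends to $S(\theta/2)$ for a decoupled solution. This is at least $c\theta^{-2/q}$ by Lemma \ref{lm:power}. We conclude by subtracting $f(\beta,0)\leq\beta e_\infty+\log2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}]
Let $\beta\geq\beta_0\geq e$ and $\mu_1=\eps\beta^{-1+2/q}$. For each $\mu\in(0,\mu_1]$ choose a positive maximizer, and let $m(\mu)$ and $\widetilde m(\mu)$ be the associated numbers. If the first alternative of Lemma \ref{lm:dich} holds at $\mu$, then
\begin{equation}\label{eq:low}
m(\mu)\leq C\mu\beta^{1-4/q}\ell(\beta).
\end{equation}
Suppose that it holds at $\mu_1$. By convexity,
\[
f(\beta,\mu_1)-f(\beta,0)\leq\beta\mu_1m(\mu_1)\leq C_0\ell(\beta).
\]
We apply Lemma \ref{lm:tfd} with $\theta=\beta/\kappa$ and $\kappa=(C_1\ell(\beta))^{q/2}$. Here $C_1$ is a large constant, and $\beta_0$ is so large that $\theta\geq2$. This gives
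\[
f(\beta,\mu_1)-f(\beta,0)\geq(C_0+3)\ell(\beta)-2\kappa\sigma(\theta)-\log2.
\]
The two bounds contradict each other unless $\beta$ belongs to
\[
\cE=\{\beta\geq\beta_0:\ \kappa\,\sigma(\beta/\kappa)>\ell(\beta)\}.
\]
For $q\geq6$, $\kappa$ is constant, and $\cE$ is empty for large $\beta_0$ by \eqref{eq:sigma}. For $q=4$ we have $1/\log\beta<C_1^2\sigma(\theta)$ on $\cE$, and $d\log\theta/d\log\beta\geq1/2$ for large $\beta_0$. So \eqref{eq:sigma} gives $\int_\cE d\beta/(\beta\log\beta)<\infty$.

Now let $\beta\notin\cE$, so that $\widetilde m(\mu_1)\geq z_*/2$, and define
\[
\mu_c=\inf\{\mu\in(0,\mu_1]:\ \widetilde m(\mu)\geq z_*/2\}.
\]
Recall that $m_-\leq m\leq m_+$, that $m_+$ is right-continuous, and that $m_-$ is left-continuous. Hence
\[
m_+(\beta,\mu_c)\geq\mu_c\chi_0+\tfrac12z_*\beta^{-2/q}.
\]
By \eqref{eq:mlin}, this forces $\mu_c\geq\frac18z_*\beta^{-1-2/q}$. For $0<\mu<\mu_c$ the first alternative holds, so
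\[
m_-(\beta,\mu_c)\leq\mu_c\chi_0+\tfrac14z_*\beta^{-2/q}.
\]
Subtracting gives the jump. The linear response bound follows from \eqref{eq:low}, applied at couplings slightly larger than $\mu$.
\end{proof}

\appendix
\section{Auxiliary Results}

This appendix collects four elementary facts used above. A \emph{finite bath} is a causal kernel whose measure has finite support.

\begin{lemma}\label{lm:bath}
The set $\cC_M$ is compact, and the finite baths are dense in it. A finite bath is a sum of kernels $\frac12(\bar vv^Tk_E+vv^*k_{-E})$ with $v\in\mathbb{C}^2$. For each summand and each site $j$, add a complex fermion $d_j$ and the term
\[
Ed_j^*d_j+i\sum_a\gamma_j^a\big(v_ad_j+\bar v_ad_j^*\big)
\]
to $H_{N,s}$. Then $Z(s,\Delta)$ is the partition function of the enlarged system divided by that of the free fermions $d_j$. For all causal $\Delta$ we have $Z(s,\Delta)>0$, the correlation functions obey \eqref{eq:holder} and depend continuously on $\Delta$, and the Green's function lies in $\cC_1$.
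\end{lemma}
\begin{proof}
For $0<\tau<\beta$, the function $E\mapsto k_E(\tau)$ is continuous, bounded by $2$, and vanishes at infinity. Compactness and density follow from vague compactness and dominated convergence.

The field $\phi_a=v_ad+\bar v_ad^*$ has the free two-point function $\frac12(vv^*k_E+\bar vv^Tk_{-E})_{ab}$. Applying Wick's theorem to the Dyson series in the coupling gives the time-ordered exponential of $N(\Delta,R)$. The total field that couples to $\gamma_j^a$ has squared norm $\rho_{aa}(\bR)$, so it is bounded uniformly on $\cC_M$. In an eigenbasis of the enlarged Hamiltonian, with Gibbs weights $p_k$, the Green's function of site $j$ is causal with
\[
\rho_{ab}=\sum_{k,l}\frac{p_k+p_l}2\,(\gamma_j^a)_{kl}\,\overline{(\gamma_j^b)_{kl}}\;\delta_{E_l-E_k},\qquad\rho(\bR)=\mathrm{Id}.
\]
By \eqref{eq:holder}, the series that define $Z(s,\Delta)$ and the unnormalized correlation functions are entire in $\Delta\in\cH$. Moreover, $\log Z(s,\cdot)$ is $CN$-Lipschitz on finite baths. All statements therefore extend to causal $\Delta$ by continuity.
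\end{proof}

\begin{lemma}\label{lm:site}
For causal $\Sigma$, put $u_n=\omega_n/2+(\wh{\Sigma_S})_n$, $y_n=\mu+(\wh{\Sigma_A})_n$ and
\[
\mathsf d_n=u_n^2+y_n^2-(\wh{\Sigma_D})_n^2-(\wh{\Sigma_X})_n^2.
\]
Then $\psi(\Sigma)=\log2+\sum_{n\geq0}\log(4\mathsf d_n/\omega_n^2)$. In particular $\psi(\Sigma)\leq\psi(\Pi\Sigma)$. If $\Sigma$ is symmetric, then so is $\nabla\psi(\Sigma)$, and its components have the transforms $u_n/\mathsf d_n$ and $y_n/\mathsf d_n$.
\end{lemma}
\begin{proof}
The single-site model is quadratic, and its equation of motion is
\[
\partial_\tau G=2\delta_0\,\mathrm{Id}+2\mu\sigma^yG+2\Sigma^T*G,
\]
where $\delta_0$ is the Dirac mass. With the Pauli matrices $\sigma^x,\sigma^y,\sigma^z$, this gives
\[
\Big(\int_0^\beta e^{i\omega_n\tau}G(\tau)\,d\tau\Big)^{-1}=-i\big(u_n+(\wh{\Sigma_D})_n\sigma^z+(\wh{\Sigma_X})_n\sigma^x\big)-y_n\sigma^y .
\]
For $n\geq0$, causality makes the matrix in the bracket on the right positive definite, so $\mathsf d_n>0$. The transforms of $G_S,G_A,G_D,G_X$ are thus $u_n,\,y_n,\,-(\wh{\Sigma_D})_n,\,-(\wh{\Sigma_X})_n$, each divided by $\mathsf d_n$. By Parseval's identity, $G=\nabla\psi$ is the gradient of $\sum_{n\geq0}\log(4\mathsf d_n/\omega_n^2)$. The constant is fixed by $\psi(0)=\log(2\cosh\beta\mu)$ and the product formula for $\cosh$.
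\end{proof}

The next bound is known for the SYK model; see \cite{ACKK} and \cite[Lemma 2.1]{He}.

\begin{lemma}\label{lm:conc}
For $s\leq1$ and causal $\Delta$, $\log Z(s,\Delta)$ is a Lipschitz function of the standard Gaussians $v_N^{-1/2}J_I$, with squared constant at most $4\beta^2/q$. Consequently its variance, $\log\bE Z-\bE\log Z$ and $\bE Z^2/(\bE Z)^2$ are bounded uniformly in $N$ and $\Delta$. Moreover, $f_N-\bE f_N\to0$ almost surely.
\end{lemma}
\begin{proof}
For a set $I'$ of size $q-1$, the self-adjoint unitaries $i^{q/2}\gamma^a_{I'\cup\{j\}}$, $j\notin I'$, anticommute. The squares of their expectations in any state therefore sum to at most one. Summing over $I'$ shows that the squares of the expectations of the $V_I$ sum to at most $4N^{q-1}/q!$. This bounds the gradient. The rest follows from Gaussian concentration and the Borel-Cantelli lemma.
\end{proof}

\begin{lemma}\label{lm:quad}
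For all $\beta>0$ and $\mu\geq0$, we have $0\leq f(\beta,\mu)-f(\beta,0)\leq\beta^2\mu^2$.
\end{lemma}
\begin{proof}
The lower bound holds because $\log Z_N$ is convex and even in $\mu$. Let $t=\tanh\beta\mu$, and let $c_I$ be the Gibbs expectation of $\gamma_I^L$ for $H^L$. The Gibbs expectation of $\gamma_I^R$ for $H^R$ is $\bar c_I$, and $\bar c_I=(-1)^{|I|/2}c_I$ for even $|I|$. The Golden-Thompson inequality gives
\[
\frac{Z_N(\beta,\mu)}{Z_N(\beta,0)}\leq\cosh^N(\beta\mu)\sum_{|I|\text{ even}}t^{|I|}|c_I|^2=\cosh^N(\beta\mu)\sum_{|I|\text{ even}}t^{|I|}(-1)^{|I|/2}c_I^2.
\]
The last sum is the expectation of $\prod_j(1+t\gamma_j^L\gamma_j^R)$ in the product state in which both copies have the expectations $c_I$. This operator has norm $(1+t^2)^{N/2}$. Hence $f(\beta,\mu)-f(\beta,0)\leq\frac12\log\cosh(2\beta\mu)\leq\beta^2\mu^2$.
\end{proof}

\end{document}
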